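# A quasi-polynomial Bogolyubov lemma for amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conant, Hrushovski and Pillay proved a Bogolyubov lemma for sets of measure $\alpha$ in amenable groups, with no explicit bounds. We prove all three of its conclusions with quasi-polynomial bounds, using ordinary Bohr sets in subgroups of finite index. For their original statement, which uses conjugation-invariant Bohr sets, we show that the optimal bound for a fixed small error is a tower of height $\Theta(\log(1/\alpha))$. The results are new already for finite groups.

## 1. Introduction

Throughout, $G$ is a discrete amenable group, $\mu$ is a left-invariant finitely additive probability measure on its subsets, and $A\subseteq G$ has $\mu(A)\ge\alpha>0$. Put $L=\log(3/\alpha)$. The constants $c,C>0$ and all unsubscripted implied constants are absolute. We seek large structured sets $B$ such that

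- **(i)** $B\subseteq(AA^{-1})^2$;
- **(ii)** $AAA^{-1}$ contains a left translate of $B$;
- **(iii)** $\mu(B\setminus AA^{-1})<\epsilon\,\mu(B)$.

### Previous results

A *$(\delta,\mathrm U(n))$-Bohr neighbourhood* is a set $\{g:\|\rho(g)-1\|<\delta\}$, where $\rho:G\to \mathrm U(n)$ is a homomorphism and the norm is the operator norm. Conant, Hrushovski and Pillay [CHP, Theorem 1.2] showed that, for any positive function $\epsilon=\epsilon(\delta,n)$, some such set satisfies (i)–(iii) with $n,\delta^{-1}=O_{\alpha,\epsilon}(1)$.

Their proof gives no explicit bounds. Neither does Conant's earlier result for finite groups [Co], nor the later proof in [CP]. Conant and Terry [CT] note the lack of an effective proof even for finite groups. Björklund and Griesmer [BG] prove a result close to (ii) that bounds the number of representations involved, but not their degrees.

Good bounds are known in special classes of groups.

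- In finite abelian groups, Sanders [Sa] proved (i) with a Bohr set of rank $O(L^4)$. The current record is rank $O(L^3)$ and radius $cL^{-3}$, due to Fei [Fe] and to Hosseini, Kelley and Lovett [HKL]. Polylogarithmic rank in statements like (ii) and (iii) comes from the method of Kelley and Meka [KM, BS].
- Polynomial bounds for (i) are known in $\mathrm{SL}_n(\mathbb F_q)$ [EKL]. They are also known in alternating groups, with longer products and a restriction on the density [KL].

### New results

A *Bohr set of index $I$, rank $r$ and radius $\delta\le1$* is a set
$$\{h\in H:|\chi(h)-1|<\delta\text{ for all }\chi\in\Gamma\},$$
where $H\le G$ has index $I$ and $\Gamma$ consists of $r$ homomorphisms $H\to S^1$. It has measure at least $I^{-1}(\delta/8)^r$. The subgroup $H$ need not be normal.

**Theorem A.** *Let $0<\epsilon\le1$ and $P=\log(3/(\alpha\epsilon))$. There is a Bohr set $B$ satisfying (i), (ii) and (iii), with*
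$$\text{rank }O(P^2L^5),\qquad \text{radius}\ge(2P)^{-O(L)},\qquad \text{index}\le\exp\big(O(P^6L^{17}\log^2 2P)\big).$$
*In particular, $\mu(B)\ge\exp(-O(P^{24}))$.*

For (i) alone, the best known abelian rank and radius hold in every amenable group.

**Theorem B.** *The set $(AA^{-1})^2$ contains a Bohr set of rank $O(L^3)$, radius $cL^{-3}$ and index at most $\exp(O(L^6))$.*

If $G$ has exponent $N$, taking the common kernel of the characters gives a subgroup of index $\exp(O(L^6+L^3\log N))$ inside $(AA^{-1})^2$.

Our third theorem concerns the exact statement of [CHP]. Let $\operatorname{tw}(0)=1$ and $\operatorname{tw}(h+1)=2^{\operatorname{tw}(h)}$.

**Theorem C.**

1. *Given $\epsilon:\mathbb R^+\times\mathbb Z^+\to\mathbb R^+$, put*
$$E(M)=\exp\Big(\big(M+L+\max_{j,n\in\mathbb Z\cap[1,M]}\log^+\tfrac1{\epsilon(1/j,n)}\big)^C\Big).$$
*Some $(\delta,\mathrm U(n))$-Bohr neighbourhood satisfies (i)–(iii) with error $\epsilon(\delta,n)$, where $n$ and $\delta^{-1}$ are at most the $\lceil26L\rceil$-th iterate of $E$ at $20$. For constant $\epsilon$, this is a tower of height $O_\epsilon(L)$.*
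2. *For every sufficiently small $\alpha$ there are a finite group $G$ and a set $A$ of density at least $\alpha$ such that every $(\delta,\mathrm U(n))$-Bohr neighbourhood satisfying (iii) with $\epsilon=1/4$ has $n\ge\operatorname{tw}(\lfloor cL\rfloor)$.*

The main new tool is Lemma 3. After passing to a subgroup of quasi-polynomial index, it gives a spectral gap in every irreducible representation of moderate dimension greater than one. This lets us adapt the abelian methods of [CS, Sa, KM, BS, HKL]. The upper bounds use the classification of finite simple groups, through Lemma 1. We do not improve the known bounds for abelian groups or for the families in [EKL, KL].

## 2. Lines with small orbits

We use the following consequence of the classification.

**Fact.** *Let $Q$ be a finite quasisimple group with a faithful irreducible complex representation of degree $d$. Unless $Q\cong\mathrm{Alt}(m)$ with $m\ge8$, we have $\log|\operatorname{Aut}Q|=O(\log^2d)$.*

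Indeed, put $S=Q/Z(Q)$. The group $\operatorname{Aut}Q$ embeds in $\operatorname{Aut}S$, and $|\operatorname{Aut}S|\le|S|^2$ since $S$ is $2$-generated [AG]. Finitely many $S$ may be ignored. If $S$ is of Lie type of rank $l$ over $\mathbb F_q$, then $|S|\le q^{O(l^2)}$ and $d\ge q^{cl}$ [LS]. The remaining case is the double cover of $\mathrm{Alt}(m)$, where $d\ge2^{cm}$ [Wa].

**Lemma 1.** *Let $X$ be a compact group with abelian identity component, and let $V$ be an irreducible unitary representation of dimension $d$. Some line in $V$ has an orbit of size at most $\exp(C\log^2d)$.*

*Proof.* We use the standard analysis of primitive linear groups, as in [Col]. We induct on $d$, the case $d=1$ being trivial. Replace $X$ by its image in $\mathrm U(V)$.

Suppose a closed normal subgroup has $t\ge2$ isotypic components on $V$. By Clifford's theorem, the stabiliser of one component has index $t$ and acts irreducibly on it. Induction gives an orbit of size at most $t\exp(C\log^2(d/t))\le\exp(C\log^2d)$, provided $C\ge2$.

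We may therefore assume that the identity component is scalar. Replace $X$ by the finite group $\mathbb C^\times X\cap\mathrm{SL}(V)$, which has the same orbits on lines. Applying the previous paragraph again, we may assume that $V$ is isotypic for every normal subgroup. In particular, every abelian normal subgroup lies in the scalar group $Z=Z(X)$.

Let $F$ be the Fitting subgroup of $X$ and $Q_1,\dots,Q_t$ its components. These groups commute pairwise, and the centraliser of their product is $Z(F)=Z$ [As, §31].

If $F$ had nilpotency class $k\ge3$, the $(k-1)$-th term of its lower central series would be abelian, normal and noncentral. So $F/Z$ is abelian. Each $x\in F\setminus Z$ is therefore conjugate to $zx$ for some scalar $z\neq1$, and has trace zero. Thus coset representatives for $F/Z$ are orthogonal in $\operatorname{End}V$, and $|F/Z|\le d^2$. The number of automorphisms of $F$ fixing $Z$ pointwise is at most
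$$|\operatorname{Aut}(F/Z)|\,|\operatorname{Hom}(F/Z,Z)|\le (d^2)^{2\log_2d}\,d^2 .$$

The restriction of $V$ to $Q_1\cdots Q_t$ is a multiple of $W_1\otimes\dots\otimes W_t$, where $W_i$ is a faithful irreducible $Q_i$-module of dimension $d_i\ge2$. Hence $t\le\log_2d$ and $\sum\log^2d_i\le\log^2d$.

Call a component *alternating* if it is $\mathrm{Alt}(m)$ with $m\geq 8$, and let $N$ be the product of these components. Suppose an element normalises every component, acts by inner automorphisms on the alternating ones, and centralises $F$ and the other components. Then it lies in $NZ$. By the Fact,
$$[X:NZ]\le t!\,2^t\exp(O(\log^2d))=\exp(O(\log^2d)).$$

Now let $Q_i=\mathrm{Alt}(m)$ be alternating, so that $m\le d_i+1$. Choose an irreducible $\mathrm{Sym}(m)$-module of dimension at most $2d_i$ whose restriction is a sum of conjugates of $W_i$. A Young diagram other than a row or a column either has at least two removable corners, or has two after one box is removed. By the branching rule, at most two restrictions $\mathrm{Sym}(j)\downarrow\mathrm{Sym}(j-1)$ therefore produce a constituent of at most half the dimension.

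So $\mathrm{Sym}(m-k)$ stabilises a line for some $k\le2\log_2(2d_i)$. Consequently, a conjugate of $\mathrm{Alt}(m-k)$ fixes a nonzero vector of $W_i$. Its index is at most $m^k=\exp(O(\log^2d_i))$. Tensor these vectors together, with arbitrary nonzero vectors in the other factors. The resulting line has an $NZ$-orbit of size $\exp(O(\log^2d))$. ∎

## 3. Passing to a compact group

Groups act on functions by $(gu)(x)=u(g^{-1}x)$. The next lemma is a form of the standard Kronecker factor reduction; compare [BG].

**Lemma 2.** *There are a compact metrisable group $K$ with abelian identity component and Haar probability measure $m$, a homomorphism $\iota:G\to K$ with dense image, and a Borel function $f:K\to[0,1]$ with $\int f\,dm\ge\alpha$, such that the symmetric open set $U=\{x\in K:\langle xf,f\rangle>0\}$ has the following properties.*

- *(a) $\iota^{-1}(UU)\subseteq(AA^{-1})^2$.*
- *(b) If $\int_{\iota(g)U}f\,dm>0$, then $g\in AAA^{-1}$.*
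- *(c) For closed $Y\subseteq K$, $\mu(\iota^{-1}(Y)\setminus AA^{-1})\le m(Y\setminus U)$. For open $O\subseteq K$, $\mu(\iota^{-1}(O))\ge m(O)$.*

*Proof.* Start with the Bohr compactification $\iota:G\to K$. Left-invariant measures on $G$ correspond to invariant Radon probability measures on its Stone–Čech compactification $\Omega$. The map $\iota$ extends continuously and equivariantly to $\Omega$, and sends each such measure to $m$. Hence $\mu(\iota^{-1}Y)\le m(Y)$ for closed $Y$, and the reverse inequality holds for open sets.

Choose an extreme invariant measure $\mu_0$ with $\mu_0(A)\ge\alpha$. Invariant functions in $L^2(\Omega,\mu_0)$ are constant. Every finite-dimensional invariant subspace lies in $L^2(K)$. To see this, take an orthonormal basis, which gives a vector-valued function $u$ with $u(gx)=\pi(\iota g)u(x)$ for a unitary representation $\pi$ of $K$. Then $\pi(\iota x)^{-1}u(x)$ is invariant, hence constant.

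Write $1_A=f+w$, where $f$ is the conditional expectation onto $L^2(K)$. With $\varphi(x)=\langle xf,f\rangle$, we have
$$\mu_0(A\cap gA)=\varphi(\iota g)+\langle gw,w\rangle .$$
For any left-invariant measure $\mu'$, consider the weakly defined operator $\int\langle\,\cdot\,,gw\rangle gw\,d\mu'(g)$. It is positive, and has finite trace by Bessel's inequality. It commutes with $G$ and vanishes on $L^2(K)$. An eigenspace with nonzero eigenvalue would be a finite-dimensional invariant subspace orthogonal to $L^2(K)$, so the operator is zero. Thus $\int|\langle gw,w\rangle|^2d\mu'(g)=0$. For $\eta>0$, put $U_\eta=\{\varphi>\eta\}$. It follows that
$$N_\eta=\iota^{-1}(U_\eta)\setminus AA^{-1}$$
is null for every left-invariant measure on $G$.

The function $f$ has only countably many nonzero Fourier coefficients, so we may replace $K$ by a metrisable quotient. By the Tits alternative [Ti], a complex linear group with no nonabelian free subgroup is virtually solvable. So the image of $K$ in each finite-dimensional representation has solvable, hence abelian, identity component. These representations separate points, so $K$ has abelian identity component.

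For (a), suppose $\iota g\in UU$. For some $\eta$, the open set $U_\eta\cap\iota(g)U_\eta$ is nonempty. Its preimage has positive measure, so contains some $h\notin N_\eta\cup gN_\eta$. Both $h$ and $g^{-1}h$ lie in $AA^{-1}$, so $g\in(AA^{-1})^2$.

For (b), if $\eta$ is small enough then
$$0<\int f(x)\big(\varphi(\iota(g)^{-1}x)-\eta\big)_+dm(x)=\int_A\big(\varphi(\iota(g^{-1}a))-\eta\big)_+d\mu_0(a).$$
Since $gN_\eta$ is null, some $a\in A$ has $g^{-1}a\in AA^{-1}$. Hence $g\in aAA^{-1}$.

For (c), use $\iota^{-1}(Y)\setminus AA^{-1}\subseteq\iota^{-1}(Y\setminus U_\eta)\cup N_\eta$ and let $\eta\to0$. ∎

We fix $K,\iota,f,U$ until the end of Section 7.

## 4. Spectral gaps and almost-periods

For a closed subgroup $H\le K$, let $m_H$ be its Haar probability measure and $H'$ its closed commutator subgroup. Representations are continuous and unitary, and *characters* are one-dimensional representations. A measure $\nu$ acts by $\pi(\nu)=\int\pi\,d\nu$, and in particular on functions by $\nu u=\int gu\,d\nu(g)$. Its image under inversion is $\check\nu$.

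A *frame* $(H,\Gamma)$ consists of an open subgroup $H$ and a finite set $\Gamma$ of its characters. Fix a frame and put
$$r=|\Gamma|+1,\qquad \ell(x)=\ell_\Gamma(x)=\max_{\chi\in\Gamma}|\chi(x)-1|,\qquad B(\delta)=\{x\in H:\ell(x)<\delta\},$$
with $\ell=0$ if $\Gamma$ is empty. The function $\ell$ is symmetric and subadditive, and factors through $H/H'$. Dividing the circle, or the arc $|z-1|<2\delta$, into arcs shorter than $\delta$ gives
$$m_H(B(\delta))\ge(\delta/8)^r\quad(\delta\le1),\qquad m_H(B(2\delta))\le7^rm_H(B(\delta))\quad(\delta>0).\tag{1}$$

Define the probability measure $\beta_\lambda=\beta_{\Gamma,\lambda}=Z(\lambda)^{-1}e^{-\lambda\ell}m_H$. It is symmetric, conjugation-invariant and $H'$-invariant. Translation by $g\in H$, on either side, changes its density by a factor of at most $e^{\lambda\ell(g)}$.

Since $Z(\lambda)=\int_0^\infty m_H(B(t/\lambda))e^{-t}dt$, (1) gives $Z(\lambda/2)\le e^{2r}Z(\lambda)$. By Jensen's inequality,
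$$\int e^{s\ell}d\beta_\lambda=\frac{Z(\lambda-s)}{Z(\lambda)}\le e^{4rs/\lambda}\quad(0\le s\le\lambda/2),\qquad\int\ell\,d\beta_\lambda\le\frac{4r}\lambda.\tag{2}$$
Also, (1) gives $\beta_\lambda\le e(8\lambda)^rm_H$ for $\lambda\ge1$.

Let $\Pi_d$ be the projection of $L^2(H)$ onto the sum of its irreducible subrepresentations of dimension at most $d$. For a probability measure $\sigma\le Mm_H$, Plancherel's theorem gives $\dim\pi\cdot\|\pi(\sigma)\|^2\le M$ for every irreducible $\pi$. Hence
$$\|(1-\Pi_d)\check\sigma\|\le\sqrt{M/d}.\tag{3}$$

**Lemma 3.** *Let $T\subseteq H$ be closed, with $\beta_\lambda(T)\ge e^{-R}$, and let $d\ge2$. There are an open subgroup $J\le H$ with $\log[H:J]=O(R\log^2d)$ and a probability measure $\nu$ on $J'\cap TT^{-1}$ such that $\|\pi(\nu)\|\le1/4$ for every irreducible representation $\pi$ of $J$ with $2\le\dim\pi\le d$.*

*Proof.* For open $J\le H$, put
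$$\Phi(J)=\sup_{y\in H}m_{J'}(Ty)\le 1.$$
Since $\beta_\lambda=m_{H'}*\beta_\lambda$, we have $\Phi(H)\ge e^{-R}$. Let $N_d=\exp(C\log^2d)$, as in Lemma 1. Start with $J=H$. Whenever an open subgroup $I\le J$ of index at most $N_d$ has $\Phi(I)>\frac54\Phi(J)$, replace $J$ by $I$. This stops after at most $5R$ steps, which gives the index bound.

Choose $y$ with $\tau=m_{J'}(Ty)\ge\frac56\Phi(J)$, and let $\nu_0$ be $m_{J'}$ conditioned on $Ty$. For any open $I\le J$ of index at most $N_d$, the density of $m_{I'}*\nu_0$ with respect to $m_{J'}$ is
$$z\longmapsto m_{I'}(Tyz^{-1})/\tau\le\tfrac32 .$$
So the signed measure $\kappa=3m_{J'}-2\nu_0$ has the property that $m_{I'}*\kappa$ is a probability measure for every such $I$.

Let $\pi$ be as in the statement. By Lemma 1, some such $I$ stabilises a line, so $I'$ fixes a nonzero vector. Taking matrix coefficients against this vector realises $\pi$ in a subspace of $L^2(J)$ consisting of continuous right-$I'$-invariant functions. Every continuous right-$I'$-invariant function $u$ satisfies
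$$(\kappa u)(x)=\int u(g^{-1}x)\,d(m_{xI'x^{-1}}*\kappa)(g),$$
because the integrand is unchanged when $g$ is multiplied on the left by an element of $xI'x^{-1}$. The measure on the right is a probability measure, since $xI'x^{-1}=(xIx^{-1})'$. By Jensen's inequality, $|\kappa u|^2\le\kappa(|u|^2)$ pointwise. Integrating over $J$ gives $\|\pi(\kappa)\|\le1$.

Since $\pi$ is irreducible of dimension greater than one, it has no nonzero $J'$-fixed vector. Thus $\pi(\kappa)=-2\pi(\nu_0)$ and $\|\pi(\nu_0)\|\le1/2$. Take $\nu=\nu_0*\check\nu_0$. ∎

Characters are handled by a local form of Chang's lemma [Ch, Sa]. The Riesz-product proof below is in the spirit of Lee [Le].

**Lemma 4.** *Let $T\subseteq H$ be closed, with $\beta_\lambda(T)\ge e^{-R}$, and let $J\le H$ be open. There are a set $\Delta$ of characters of $J$, consisting of $\Gamma|_J$ and at most $13R$ others, and a probability measure $\nu$ on $J\cap TT^{-1}$, such that every character $\chi$ of $J$ with $|\chi(\nu)|>1/4$ satisfies*
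$$|\chi-1|\le8(\lambda+13R)\,\ell_\Delta .$$

*Proof.* Choose a coset $Jy$ on which $T$ has conditional $\beta_\lambda$-measure at least $e^{-R}$. Put $T_0=J\cap Ty^{-1}$. Start with the probability measure $\omega$ on $J$ whose density is proportional to $e^{-\lambda\ell(xy)}$. Write $\omega^T$ for $\omega$ conditioned on $T_0$.

Suppose $|\chi(\omega^T)-\chi(\omega)|\ge1/4$ for some character $\chi$. For a suitable $z\in S^1$, the function $h=\operatorname{Re}(z\chi)$ has $\int h\,d\omega^T\ge\int h\,d\omega+1/4$. Replace $\omega$ by the normalisation of $(2+h)\omega$. This multiplies $\omega(T_0)$ by
$$\frac{2+\int h\,d\omega^T}{2+\int h\,d\omega}\ge\frac{13}{12}.$$
The process therefore stops within $13R$ steps. Let $\Delta$ consist of $\Gamma|_J$ and the characters used, and let $\nu$ be the convolution of the final $\omega^T$ with its image under inversion.

Left translation by $g\in J$ changes the logarithm of the final density of $\omega$ by at most $s=(\lambda+13R)\ell_\Delta(g)$. Hence
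$$|\chi(g)-1|\,|\chi(\omega)|\le\|g\omega-\omega\|_1\le2s.$$
If $|\chi(\nu)|>1/4$, then $|\chi(\omega^T)|>1/2$, and so $|\chi(\omega)|>1/4$. The bound follows. ∎

Next is a weighted form of the Croot–Sisask lemma [CS, Sa].

**Lemma 5.** *Let $\sigma\le e^D\beta_\lambda$ be a probability measure, with $D\ge1$. Let $S\subseteq H$ be Borel, let $k$ be a positive integer, and put*
$$\Psi(g)=\iint1_S(xgz^{-1})\,d\sigma(x)\,d\sigma(z).$$
*There is a closed set $T\subseteq H$ with $\beta_{8rk\lambda}(T)\ge\exp(-O(k^2D^2))$ such that $|\Psi(g)-\Psi(1)|\le0.005$ for all $g\in(TT^{-1})^k$.*

*Proof.* Use the norm of $L^{q}(\beta_\lambda)$ with $q=2D$, and put $\eta=1/(4000k)$. For $\mathbf x\in H^n$, define
$$F(y)=\int1_S(xy)\,d\sigma(x),\qquad F_{\mathbf x}(y)=\frac1n\sum_{i=1}^n1_S(x_iy).$$
Then $F_{\mathbf xt^{-1}}=tF_{\mathbf x}$. For $\mathbf x\sim\sigma^n$, Hoeffding's inequality gives $\mathbb E\|F_{\mathbf x}-F\|^q\le(Cq/n)^{q/2}$. So for some $n=O(k^2D)$, the closed set $\mathcal G=\{\mathbf x:\|F_{\mathbf x}-F\|\le\eta\}$ has $\sigma^n(\mathcal G)\ge1/2$.

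Let $W=\{t:\ell(t)\le1/(k\lambda)\}$. By (2), $\beta_{8rk\lambda}(W)\ge1/2$. For $t\in W$ we have $\beta_\lambda^n(\mathcal Gt)\ge\frac12e^{-(D+1)n}$. By Fubini's theorem, for some $\mathbf x$ the set $T=\{t\in W:\mathbf xt^{-1}\in\mathcal G\}$ has $\beta_{8rk\lambda}(T)\ge\frac14e^{-(D+1)n}$.

Every $g\in(TT^{-1})^k$ has $\lambda\ell(g)\le2$, so acts with norm at most $3$. For $s,t\in T$,
$$\|st^{-1}F-F\|\le\|st^{-1}(F-tF_{\mathbf x})\|+\|sF_{\mathbf x}-F\|\le4\eta.$$
Telescoping gives $\|gF-F\|\le12k\eta$ for $g\in(TT^{-1})^k$. Finally, $\Psi(g)=\int g^{-1}F\,d\check\sigma$, so Hölder's inequality gives $|\Psi(g)-\Psi(1)|\le e^{D/q}\cdot12k\eta\le0.005$. ∎

## 5. Proof of Theorem B

**Step 1: averaging over a commutator subgroup.** Use the frame $(K,\emptyset)$, so that $\beta_\lambda=m$. Take $\sigma=fm/\int f\,dm$, $S=U$ and $D=L$. The density of $\sigma*\check\sigma$ vanishes off $U$, so $\Psi(1)=1$.

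Choose $k=O(L)$ and $d=\exp(O(L))$ with
$$\alpha^{-1/2}\big(4^{-k}+2(\alpha d)^{-1/2}\big)\le0.005.$$
Apply Lemma 5, and then Lemma 3 with $R=O(L^4)$. We obtain $J$ and $\nu$, with $\log[K:J]=O(L^6)$.

Let $F=\check\sigma1_U$, as in Lemma 5, and put $\bar F=m_{J'}F$. Both $\nu$ and $m_{J'}$ act as the identity in one-dimensional representations of $J$. So $\nu^{*k}-m_{J'}$ has norm at most $4^{-k}$ on the range of $\Pi_d$. Together with (3), this gives
$$\|\nu^{*k}F-\bar F\|_2\le4^{-k}+2(\alpha d)^{-1/2}.$$
Lemma 5 gives $\int\nu^{*k}F\,d\check\sigma\ge0.995$, and the density of $\check\sigma$ has $L^2$ norm at most $\alpha^{-1/2}$. Therefore $\int\bar F\,d\check\sigma\ge0.99$, and so $m(\bar F\ge0.98)\ge\alpha/2$.

**Step 2: finding the characters.** We use the exponential weights of [HKL]. Put
$$s=100L,\qquad\zeta=e^{s\bar F}/\|e^{s\bar F}\|_2,\qquad\omega=\zeta^2m.$$
Then $\omega(\bar F\le0.95)\le(2/\alpha)e^{-6L}<0.01$. Since $\omega$ is left-$J'$-invariant, $\int F\,d\omega=\int\bar F\,d\omega\ge0.9$. So some $x_0\in K$ has $\omega(x_0^{-1}U)\ge0.9$.

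Put $\zeta_{\mathbf x}=\exp(s\,m_{J'}F_{\mathbf x})/\|e^{s\bar F}\|_2$. For fixed $y$ and $\mathbf x\sim\sigma^n$, the variable $\xi=(m_{J'}F_{\mathbf x}-\bar F)(y)$ is a centred average of $n$ independent $[0,1]$-valued variables. Jensen's inequality and Hoeffding's lemma give
$$\mathbb E(e^{s\xi}-1)^2\le\mathbb Ee^{2s\xi}-1\le e^{s^2/(2n)}-1.$$
So for some $n=O(L^2)$, the set $\mathcal G=\{\mathbf x:\|\zeta_{\mathbf x}-\zeta\|_2\le0.01\}$ has $\sigma^n(\mathcal G)\ge1/2$, and hence $m^n(\mathcal G)\ge\alpha^n/2$.

By averaging, for some $\mathbf x$ the closed set $T_1=\{t\in J:\mathbf xt^{-1}\in\mathcal G\}$ has $m_J(T_1)\ge\alpha^n/2$. Since $J'$ is normal in $J$, we have $\zeta_{\mathbf xt^{-1}}=t\zeta_{\mathbf x}$ for $t\in J$. Hence $\|g\zeta-\zeta\|_2\le0.02$ for $g\in T_1T_1^{-1}$.

Apply Lemma 4 to $T_1$ in the frame $(J,\emptyset)$, with $\lambda=1$ and $R=O(L^3)$. This gives $\Delta$ and a measure $\nu_2$. Being $J'$-invariant, $\zeta$ is an orthogonal sum of $J$-eigenvectors. Since $\|\nu_2\zeta-\zeta\|_2\le0.02$, the part belonging to characters with $|\chi(\nu_2)|\le1/4$ has norm at most $0.03$. Lemma 4 controls the other characters. So for a suitable $c$,
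$$\|b\zeta-\zeta\|_2\le0.1\qquad\text{whenever }b\in J,\ \ell_\Delta(b)<cL^{-3}.$$

For such $b$ we have $\|b\omega-\omega\|_1\le0.2$. Thus $bx_0^{-1}U$ meets $x_0^{-1}U$, which means that $x_0bx_0^{-1}\in UU$. Conjugate $(J,\Delta)$ by $x_0$, pull back to $G$, and apply Lemma 2(a). ∎

## 6. The density increment

For a frame and an integer $\lambda\ge1$, define
$$a(H,\Gamma,\lambda)=\max_{y\in K}\int f(xy)\,d\beta_{\Gamma,\lambda}(x).$$
The integral is continuous in $y$ and has mean $\int f\,dm$, so $\alpha\le a\le1$.

**Proposition 6.** *Let $p\ge100$ be even. Put $\lambda'=10^4r^2p\lambda$ and $\gamma=\beta_{\lambda'}*\beta_{\lambda'}$. At least one of the following holds.*

*(a) $\gamma(xU)\ge1-2^{1-p}$ for every $x\in B(1/(10\lambda))$.*

*(b) There are a frame $(J,\Delta)$ with $J\le H$ and a positive integer $\lambda_1\le(rpL)^{O(1)}\lambda$ such that $a(J,\Delta,\lambda_1)\ge1.04\,a(H,\Gamma,\lambda)$ and*
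$$|\Delta|\le|\Gamma|+O(p^2L^4),\qquad\log[H:J]=O\big(p^2L^4(pL+r\log(rp\lambda))^2\big).$$

*Proof.* Steps 1 and 2 adapt the positivity and sifting arguments of [KM]. Step 3 follows the Fourier step of [BS], with Lemma 3 as the additional input.

Right translation of $f$ changes neither $U$ nor the quantities $a(\cdot)$. So assume that $a=a(H,\Gamma,\lambda)$ is attained at $y=1$. In $L^2(H)$, let $v$ be the square root of the density of $\beta_\lambda$, and put $u=fv/a$. Then
$$\|v\|^2=\langle u,v\rangle=1,\qquad\|u\|^2\le1/\alpha,\qquad e^{-\lambda\ell(g)/2}v\le gv\le e^{\lambda\ell(g)/2}v.\tag{4}$$
For $g\in H$, put $\phi(g)=\langle gu,u\rangle$ and $\psi(g)=\langle g(u-v),u-v\rangle$. The function $\phi$ is nonnegative and vanishes off $U$. Expanding $\psi$ and using (4) gives
$$|\phi-1-\psi|\le3(e^{\lambda\ell/2}-1).\tag{5}$$

**Step 1: positivity.** Put $\xi=(u-v)^{\otimes j}$. Since $\beta_{\lambda'}$ is symmetric and conjugation-invariant, for $x\in H$ we have
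$$\left|\int\psi(x^{-1}g)^j\,d\gamma(g)\right|=|\langle x^{-1}\beta_{\lambda'}\xi,\beta_{\lambda'}\xi\rangle|\le\|\beta_{\lambda'}\xi\|^2=\int\psi^jd\gamma.\tag{6}$$
In particular, all moments of $\psi$ are nonnegative.

Suppose $\int\psi^pd\gamma\le4^{-p}$. If $x,g\in B(1/(10\lambda))$ and $g\notin xU$, then (5) gives $|\psi(x^{-1}g)|>1/2$. For fixed $x$, these $g$ have $\gamma$-measure at most $2^{-p}$, by (6). Also, (2) gives
$$\gamma\big(\ell\ge1/(10\lambda)\big)\le e^{4r-\lambda'/(20\lambda)}\le2^{-p}.$$
So (a) holds.

Assume from now on that $\int\psi^pd\gamma>4^{-p}$, and put $q=5p$. Then
$$\int(1+\psi)^qd\gamma\ge\binom{5p}p4^{-p}\ge\frac{(5/4)^q}{q+1}\ge1.23^q.$$
The inequality $e^t-1\le e^{200t}/200$ for $t\ge0$, together with (2), gives
$$\|e^{\lambda\ell/2}-1\|_{L^q(\gamma)}\le e^{800r\lambda/\lambda'}/200\le0.01.$$
By (5), $\int\phi^qd\gamma\ge1.2^q$.

**Step 2: sifting.** For $\mathbf y\in H^q$, put
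$$W_{\mathbf y}(x)=\prod_iu(xy_i),\qquad N(\mathbf y)=\int W_{\mathbf y}\,d\beta_{\lambda'},\qquad V(\mathbf y)=\prod_iv(y_i).$$
When $N(\mathbf y)>0$, let $\sigma_{\mathbf y}=W_{\mathbf y}\beta_{\lambda'}/N(\mathbf y)$. Since $\phi(xz^{-1})=\int u(xy)u(zy)\,dm_H(y)$, we have the identity of measures
$$\phi^q\gamma=\int N(\mathbf y)^2\,\sigma_{\mathbf y}*\check\sigma_{\mathbf y}\;dm_H^q(\mathbf y).$$

Let $S=\{\phi>1.1\}$. The measure above has total mass at least $1.2^q$, and mass at most $1.1^q$ off $S$. The tuples with $N\le V$ contribute at most $\int V^2=1$. So for some $\mathbf y$ with $N(\mathbf y)>V(\mathbf y)$, the measure $\sigma=\sigma_{\mathbf y}$ satisfies
$$(\sigma*\check\sigma)(S)\ge1-\frac{1.1^q}{1.2^q-1}\ge0.995.$$
Put $\lambda''=\lambda'-q\lambda/2$. By (4) and (2),
$$\sigma\le\alpha^{-q}e^{q\lambda\ell/2}\beta_{\lambda'}\le2\alpha^{-q}\beta_{\lambda''}\le e^{qL}\beta_{\lambda''}.$$

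**Step 3: the new frame.** Choose $k=O(L)$ with $4^{-k}\le\alpha/200$. By (3) and the bound $\beta_{\lambda''}\le e(8\lambda'')^rm_H$, we can choose $d$ with
$$\|(1-\Pi_d)\check\sigma\|\le\alpha/200,\qquad\log d=O(pL+r\log(rp\lambda)).$$

Apply Lemma 5 with $\lambda''$, with $D=qL$, and with $2k$ in place of $k$. It gives $T$ with $\beta_{16rk\lambda''}(T)\ge e^{-R}$, where $R=O(p^2L^4)$. Lemma 3 then gives $J$ and $\nu_1$, and Lemma 4 gives $\Delta$ and $\nu_2$. The bounds on $[H:J]$ and $|\Delta|$ in (b) hold.

Put $\nu=(\nu_1*\nu_2)^{*k}$ and $w=\check\sigma u$. Since $\nu$ is supported on $(TT^{-1})^{2k}$,
$$\langle\nu w,w\rangle=\iiint\phi(xgz^{-1})\,d\sigma(x)\,d\nu(g)\,d\sigma(z)\ge1.1\cdot0.99=1.089.$$

Let $\Lambda=8(16rk\lambda''+13R)$. Let $\Sigma$ project $L^2(H)$ onto the closed span of the $J$-eigenvectors whose characters satisfy $|\chi-1|\le\Lambda\ell_\Delta$. The projections $\Sigma$ and $\Pi_d$ commute with each other and with $J$. By Lemmas 3 and 4, $\nu$ has norm at most $4^{-k}$ on the range of $\Pi_d(1-\Sigma)$. Therefore
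$$1.089\le\|\Sigma w\|^2+4^{-k}\|w\|^2+\|(1-\Pi_d)w\|^2\le\|\Sigma w\|^2+0.006.$$

Put $\lambda_2=\lceil4000(|\Delta|+1)\Lambda\rceil$ and $\beta^*=\beta_{\Delta,\lambda_2}$. By (2), the characters defining $\Sigma$ satisfy $|\chi(\beta^*)-1|\le10^{-3}$. Hence $\|\beta^*w\|^2\ge1.07$. By convexity, $\|\beta^*x^{-1}u\|^2\ge1.07$ for some $x\in H$. Conjugating $(J,\Delta)$ by $x$, we may assume that
$$\|\beta^*u\|^2\ge1.07.$$
The inequality $\ell\le\ell_\Delta$ on $J$ survives this conjugation, since $\ell$ is a class function on $H$.

**Step 4: the increment.** Put $\lambda_1=\lambda_2-\lambda$, which satisfies the bound in (b), and let $a_1=a(J,\Delta,\lambda_1)$. By (2), $e^{\lambda\ell_\Delta}\beta^*=\varrho\,\beta_{\Delta,\lambda_1}$ for a constant $\varrho\le1.01$. So (4) gives the pointwise bounds
$$\beta^*u\le\varrho\,(a_1/a)\,v,\qquad\beta^*v\le\varrho v.$$
Consequently,
$$1.07\le\|\beta^*u\|^2\le\varrho\,(a_1/a)\,\langle u,\beta^*v\rangle\le\varrho^2a_1/a.$$
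Thus $a_1\ge1.04a$. ∎

## 7. Proofs of Theorems A and C(1)

**Lemma 7.** *Suppose Proposition 6(a) holds with $p\ge100L$. Put $\delta_0=1/(10\lambda)$ and $\theta=1/(60r\lambda)$. For $0<\delta\le\delta_0-\theta$, the set $B=\iota^{-1}(B(\delta))$ satisfies (i) and (ii), and*
$$\mu(B\setminus AA^{-1})\le2^{2-p}\,m(B(\delta+\theta)).$$

*Proof.* For $x\in B(\delta_0)$, both $xU$ and $U$ have $\gamma$-measure greater than $1/2$. So $x\in UU$, and Lemma 2(a) gives (i).

The continuous function $z\mapsto\int f(zg)\,d\gamma(g)$ has mean at least $\alpha$. It therefore exceeds $\alpha/2$ at some $z=\iota(g_0)$. Since $2^{1-p}\le\alpha/2$, we have $\int_{xU}f(zg)\,d\gamma(g)>0$ for all $x\in B(\delta_0)$. As $\gamma$ is absolutely continuous, $\int_{zxU}f\,dm>0$. Lemma 2(b) gives $g_0B\subseteq AAA^{-1}$.

Let $Y=\{x\in H:\ell(x)\le\delta\}$. By (2), $\gamma(B(\theta))\ge1/2$, and $Y\subseteq B(\delta+\theta)g$ for every $g\in B(\theta)$. Hence
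$$\tfrac12m(Y\setminus U)\le\int_{B(\delta+\theta)}\gamma\{g:xg\notin U\}\,dm(x)\le2^{1-p}m(B(\delta+\theta)).$$
Now apply Lemma 2(c). ∎

In both proofs we start from $(H,\Gamma,\lambda)=(K,\emptyset,1)$ and apply Proposition 6 repeatedly. Since $\alpha\le a\le1$, alternative (a) holds after at most $26L$ increments.

*Proof of Theorem A.* At every step, let $p$ be the least even integer with $p\ge100P$. Throughout the iteration,
$$r=O(P^2L^5),\qquad\log\lambda=O(L\log2P).$$
Summing the index bounds gives
$$\log[K:H]=O\big(L\cdot P^2L^4\,(P^2L^6\log2P)^2\big)=O(P^6L^{17}\log^22P).$$

Consider the final frame. We have $3r\theta=\delta_0/2$ and $7^r<2^{3r}$. So by (1), one of the radii $\delta=\delta_0/2+j\theta$ with $0\le j<3r$ satisfies $m(B(\delta+\theta))\le2m(B(\delta))$. By Lemmas 7 and 2(c), the Bohr set $B=\iota^{-1}(B(\delta))$ satisfies (i), (ii) and
$$\mu(B\setminus AA^{-1})\le2^{3-p}\mu(B)<\epsilon\mu(B).\qquad∎$$

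*Proof of Theorem C(1).* At each stage put $n=[K:H]r$, $\delta=1/(20\lambda)$ and $M=\max(n,\delta^{-1})$. Initially $M=20$. Define
$$\rho=\operatorname{Ind}_H^K\Big(1\oplus\bigoplus_{\chi\in\Gamma}\chi\Big),\qquad\widetilde B=\{g\in G:\|\rho(\iota g)-1\|<\delta\}.$$
If $x\notin H$, then $\|\rho(x)-1\|\ge\sqrt2$. If $x\in H$, then $\|\rho(x)-1\|\ge\ell(x)$. So $\widetilde B\subseteq\iota^{-1}(B(\delta))$.

By a volume argument, $\mathrm U(n)$ is covered by at most $(7/\delta)^{2n^2}$ balls of radius $\delta/3$. The preimage of each lies in a left translate of $\widetilde B$. Hence $\mu(\widetilde B)\ge(\delta/7)^{2n^2}$.

At this stage use the least even $p\ge100L$ with
$$2^{2-p}<\epsilon(\delta,n)(\delta/7)^{2n^2}.$$
Then $p=O\big(L+M^3+\log^+(1/\epsilon(\delta,n))\big)$. In case (a), Lemma 7 shows that $\widetilde B$ satisfies (i)–(iii). In case (b), the new value of $M$ is at most $E(M)$, provided $C$ is large enough. Since $E$ is increasing and $E(M)\ge M$, the bound follows. ∎

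## 8. Proof of Theorem C(2)

**The groups.** Let $p_j=2$ for even $j$ and $p_j=3$ for odd $j$. Put $G_0=1$ and $G_{j+1}=V_j\rtimes G_j$, where $V_j$ is a faithful irreducible $\mathbb F_{p_j}G_j$-module of largest dimension. We check that these modules exist and grow quickly.

Certainly $V_0=\mathbb F_2$ exists. If $V_j$ exists, it is a self-centralising minimal normal subgroup of $G_{j+1}$, and hence the unique minimal normal subgroup. Let $\chi$ be a nontrivial character of $V_j$ over the algebraic closure of $\mathbb F_{p_{j+1}}$. After extension of scalars, $\chi$ occurs in some composition factor of the regular $\mathbb F_{p_{j+1}}G_{j+1}$-module. That factor is faithful, and all conjugates of $\chi$ occur in it. So $V_{j+1}$ exists, and its dimension is at least the size of any $G_j$-orbit on $V_j^*$.

For $j\ge1$, the abelian group $V_{j-1}$ acts faithfully on $V_j^*$, and semisimply by Maschke's theorem. Decompose $V_j^*$ into irreducible $V_{j-1}$-modules. A vector with a nonzero component in each has trivial stabiliser in $V_{j-1}$. Hence $\dim V_{j+1}\ge|V_{j-1}|$, and therefore
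$$\dim V_{2h}\ge\operatorname{tw}(h).$$

**The subspaces.** We claim that $V_j$ has a subspace $M_j$ of codimension at most $16$ that contains at most half of each nonzero $G_j$-orbit.

Put $p=p_j$ and $D=\dim V_j$, and choose a uniformly random linear map $\xi:V_j\to\mathbb F_p^{16}$. Fix $v\ne0$. By irreducibility, there is a basis $g_1v,\dots,g_Dv$. For each $g\in G_j$, the probability that $\xi$ kills at least $D/4$ of the vectors $gg_iv$ is at most $2^Dp^{-4D}$.

If $\ker\xi$ contains more than half the orbit of $v$, then this event occurs for at least a third of all $g$. By Markov's inequality, that has probability at most $3\cdot2^Dp^{-4D}$. Summing over $v$ gives at most $3(2/p^3)^D<1$. This proves the claim.

**The set.** Let $k=2h+1$, $G=G_k$ and $A=M_{k-1}\cdots M_1M_0$. Then $|A|/|G|\ge3^{-16k}$.

Let $g\neq1$, and take the least $j$ for which $g$ has nontrivial image $v$ in $G_{j+1}$. Then $v\in V_j$. If $g=ab^{-1}$ with $a,b\in A$, then $a$ and $b$ have the same image in $G_j$, which forces $v\in M_j$. The image of a random conjugate of $g$ is uniform on the orbit of $v$. Thus at least half of every nontrivial conjugacy class lies outside $AA^{-1}$.

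A $(\delta,\mathrm U(n))$-Bohr neighbourhood $B$ is conjugation-invariant and contains $1$. Therefore
$$|B\setminus AA^{-1}|\ge(|B|-1)/2.$$
So (iii) with $\epsilon=1/4$ forces $B=\{1\}$. The defining representation is then faithful. Diagonalising the elementary abelian group $V_{2h}$ gives $n\ge\dim V_{2h}\ge\operatorname{tw}(h)$. Taking $h$ maximal with $3^{-16(2h+1)}\ge\alpha$ completes the proof. ∎
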